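\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[subsubsection]{Fact}
\newcommand{\ali}{\refstepcounter{subsubsection}\par\medskip\noindent\textbf{\thesubsubsection}\ }
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\La{\Lambda}
\def\E{\mathcal E}\def\F{\mathcal F}\def\G{\mathcal G}\def\M{\mathcal M}
\def\LL{\mathcal L}\def\V{\mathcal V}\def\CC{\mathcal C}\def\OO{\mathcal O}
\def\GL{\mathrm{GL}}\def\Bun{\mathrm{Bun}}\def\St{\mathrm{St}}\def\sst{\mathrm{ss}}
\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}\def\Tor{\mathrm{Tor}}\def\rr{\mathbf r}

\title{Drinfeld towers of arbitrary invariant and the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
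\maketitle

\begin{abstract}
We compute the $\ell$-adic cohomology, in each degree and at every level, of the tower obtained from Drinfeld's on replacing the division algebra of invariant $1/d$ by any central simple algebra of degree $d$ over a $p$-adic field. The cohomology is admissible and multiplicity free, and its constituents are indexed by Young diagrams. Hooks give elliptic representations, as in Harris's conjecture. The other diagrams give non-elliptic representations, which do not occur in Drinfeld's case. We also determine the monodromy operator.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with uniformizer $\varpi$, residue field $\mathbb F_q$ and Weil group $W_K$, and let $\ell\ne p$. Drinfeld's symmetric space of dimension $d-1$ carries a tower of \'etale coverings. Three groups act on the cohomology of this tower: $\GL_d(K)$, $W_K$, and the units of the division algebra of invariant $1/d$.

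A conjecture of Harris describes each cohomology group in terms of elliptic representations. It follows from Boyer's global computation \cite{B1} and the Faltings--Fargues isomorphism \cite{FGL}, and Dat \cite{Dat} found the monodromy operator on the cohomology complex. Wang \cite[Th\'eor\`eme A]{W} treated the tame level by local means, and showed that its integral cohomology is admissible and torsion free. Boyer \cite{B2} has since excluded torsion at all levels.

In this article we allow any invariant. Fix $d\ge2$ and $r\in\Z$. Let $\E,\E'$ be the semistable bundles of rank $d$ and degrees $r,r+1$ on the Fargues--Fontaine curve. Their automorphism groups $G,G'$ are the unit groups of the central simple algebras of degree $d$ and invariants $r/d$, $(r+1)/d$. Let $\M$ be the space over $\mathbb C_p$ of injections $\E\to\E'$ with cokernel supported at $\infty$. Its quotients $\M_U$ by the compact open subgroups $U\subset G$ are smooth rigid spaces of dimension $d-1$. As $r$ varies, we get all basic local Shimura varieties attached to an inner form of $\GL_d$ and the cocharacter $(1,0,\dots,0)$. The Drinfeld tower is the case $r=-1$, and the Lubin--Tate tower is the case $r=0$.

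For general $r$, Hansen, Kaletha and Weinstein \cite{HKW} determine an alternating sum attached to each discrete series, up to non-elliptic terms and without the action of $W_K$. The individual degrees are known at irreducible parameters \cite{Ha,AL}, and at parameters whose constituents are in general position \cite{Ng}. The categorical correspondence, proved conditionally for $\GL_d$ in \cite{HM}, should turn the problem into one of coherent cohomology \cite{Zhu}. We give an explicit answer at all parameters.

Let $\sigma$ be an irreducible $\overline\Q_\ell$-representation of $W_K$ whose dimension $f$ divides $d$, and put $e=d/f$. Let $t,t'$ be the denominators of $r/e$, $(r+1)/e$. Denote by $\mathcal P(e,r)$ the set of Young diagrams with $e$ boxes whose $t$-core and $t'$-core are both empty. Let $\lambda\in\mathcal P(e,r)$ have Frobenius coordinates $(u_1,\dots,u_k\,|\,v_1,\dots,v_k)$, and let $c(\square)$ be the content (column minus row) of a box. Put
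\[
\phi(\sigma,\lambda)=\bigoplus_{\square\in\lambda}\sigma(c(\square)),\qquad
i(\lambda)=k-1+\sum_{c(\square)>0}w(c(\square)),
\]
where $w(x)$ is the number of integers in $[rx/e,(r+1)x/e]$, an interior point being counted twice and an endpoint once.

By the \emph{parameter} of an irreducible representation we mean its semisimplified Langlands parameter. We say that the representation \emph{starts with} $\sigma$ if, whenever it embeds in a product $\rho_1\times\dots\times\rho_g$ of supercuspidals, $\sigma$ occurs in the parameter of $\rho_1$. Each of $G,G'$ has a unique irreducible representation with parameter $\phi(\sigma,\lambda)$ that starts with $\sigma$. We denote them by $\pi(\sigma,\lambda)$ and $\pi'(\sigma,\lambda)$. Each is an explicit product of $k$ elliptic representations (\ref{young}).

\medskip\noindent\textbf{Theorem A.} (\ref{vanish}, \ref{adm}, \ref{main}, \ref{mono})
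{\it\begin{description}
\item[(a)] For every open pro-$p$ subgroup $U\subset G$, the $\Z_\ell[G']$-module $H^n_c(\M_U/\varpi^\Z,\Z_\ell)$ is admissible. It is zero for $n<d-1$ and torsion free for $n=d-1$.
\item[(b)] Put $\mathbf H^n=\varinjlim_UH_c^{d-1+n}(\M_U/\varpi^\Z,\overline\Q_\ell)(\frac{d-1}2)$, with $W_K$ acting in Weil--Deligne form. As a representation of $G\times G'\times W_K$,
\[
\mathbf H^n\cong\bigoplus_{(\sigma,\lambda)}\pi(\sigma,\lambda)^\vee\otimes\pi'(\sigma,\lambda)\otimes\sigma,
\]
the sum being over the pairs above such that $i(\lambda)=n$ and $\varpi$ acts trivially on $\pi(\sigma,\lambda)$.
\item[(c)] The monodromy operator maps the summand $(\sigma,(u_j\,|\,v_j)_j)$ isomorphically onto the summand $(\sigma(1),(u_j-1\,|\,v_j+1)_j)$ if the latter exists and lies in the same degree. Otherwise it kills it.
\end{description}}

\noindent\textbf{Remark.} (i) For $r=-1$ the set $\mathcal P(e,r)$ consists of the hooks $(i+1,1^{e-1-i})$, and $i(\lambda)=i$. Then (b) is Harris's conjecture. Its tame part is \cite[Th\'eor\`eme A(b)]{W}, up to the normalization of the actions.

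(ii) Take $d=6$ and $r=2$, so that $G=\GL_2(D_{1/3})$ and $G'=\GL_3(D_{1/2})$, and let $\sigma$ be a character. The six hooks contribute to $H^5_c,H^5_c,H^6_c,H^7_c,H^8_c,H^{10}_c$, and the monodromy on $H^5_c$ is nonzero. The diagrams $(2,2,2)$ and $(3,3)$ contribute irreducible principal series of $G$ to $H^6_c$ and $H^7_c$. Their parameters have repeated constituents, as always when $k\ge2$.

(iii) We do not decide whether there is torsion above the middle degree for general $r$. The proof is not purely local. It uses Boyer's theorem for $e=2$, the compatibility of \cite{FS} with the usual correspondence, and Dat's theorem for (c).

\medskip
The cohomology of $\M$ computes a Hecke operator on the stack of bundles. Our method attaches a sheaf on this stack to each arc in the plane that joins two lattice points and avoids the others. Straight arcs give the elliptic representations of the inner forms. The Hecke operator raises the right half of an arc by one unit, and we then resolve the crossings that this creates. Each resolution reduces to the following statement on the groups $\GL_n(K)$.

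A \emph{ribbon} on $[a,b]$ is a function $h:[a,b]\cap\Z\to\{0,\pm\frac12\}$ that vanishes exactly at $a$ and $b$. It defines an elliptic representation $\pi(h)$ with parameter $\bigoplus_{a<j\le b}\sigma(-j)$, see \ref{ell}.

\medskip\noindent\textbf{Theorem B.} (2.3)
{\it Let $h_1,h_2$ be ribbons on $[a_1,b_1]$, $[a_2,b_2]$, where the four endpoints are distinct and $a_1,a_2<0\le b_1,b_2$. On the common domain, assume $h_1(x)\ge h_2(x)$ for $x<0$ and $h_1(x)\le h_2(x)$ for $x\ge0$. Let $h_{ij}$ be the ribbon equal to $h_i$ for $x<0$ and to $h_j$ for $x\ge0$. Then $X=\pi(h_{12})\times\pi(h_{21})$ is irreducible, and for some $Y$ there are exact sequences
\[
0\to X\to\pi(h_1)\times\pi(h_2)\to Y\to0,\qquad 0\to Y\to\pi(h_2)\times\pi(h_1)\to X\to0.
\]}

Several ideas come from elsewhere. Splitting Hecke operators into invertible functors is the method of \cite{AL,Ng}. That Steinberg representations should correspond to line bundles is part of the conjectures of \cite{He,Zhu}. The exact sequences of Theorem B are obtained by the R-matrix method of Kang, Kashiwara, Kim and Oh \cite{KKKO}, brought to $p$-adic groups by Lapid and M\'inguez \cite{LM2}. Our relations between arcs resemble the skein relations of \cite{MS}.

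Section 2 proves Theorem B and shows how Young diagrams arise. In Section 3, after reminders in 3.1, we prove part (a) of Theorem A in 3.2. The sheaves attached to arcs are constructed in 3.3 and 3.4, and parts (b) and (c) are proved in 3.5.

\section{Products of elliptic representations}

Unless otherwise stated, representations are smooth, with coefficients in $\La=\overline\Q_\ell$. We fix $\sqrt q\in\La$, and let uniformizers correspond to geometric Frobenius elements.

\subsection{Reminders on elliptic representations}

\ali Let $G_{n,m}$ be the automorphism group of the semistable bundle of rank $n$ and degree $m$. Among groups with a given slope $m/n$, we write $\times$ for normalized parabolic induction and $\rr$ for the normalized Jacquet functors. The two adjunctions read
\begin{equation}\label{adj}
\begin{split}
\Ext^*(V,\pi_1\times\pi_2)&=\Ext^*(\rr V,\pi_1\otimes\pi_2),\\
\Ext^*(\pi_2\times\pi_1,V)&=\Ext^*(\pi_1\otimes\pi_2,\rr V).
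\end{split}
\end{equation}
A \emph{word} of an irreducible representation is a sequence of supercuspidals whose tensor product occurs in one of its Jacquet modules.

Fix an irreducible $\sigma$ of dimension $f$. Put $\sigma_j=\sigma(-j)$, $(a,b]=\{a+1,\dots,b\}$, and $\phi_S=\bigoplus_{j\in S}\sigma_j$ for $S\subset\Z$ finite. For $\alpha\in\Q$ with denominator $t$, let $\tau_\alpha(a)$ be the discrete series of $G_{tf,t\alpha}$ with parameter $\phi_{(a,a+t]}$.

\begin{fact}[\cite{DKV,Ta,Ze}]\label{class}
(a) The $\tau_\alpha(a)$ are supercuspidal. Every supercuspidal representation of a group $G_{n,m}$ has this form, for some $\sigma$.

(b) Take a finite set of distinct $\tau_\alpha(a)$, and join $\tau_\alpha(x-t)$ to $\tau_\alpha(x)$ by an edge \emph{labelled} $x$. The irreducible representations with this cuspidal support correspond to the orientations of the resulting graph. The words of each are the orderings compatible with its orientation, with multiplicity one.
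\end{fact}

\ali\label{ell} If $t$ divides $b-a$, the set $\{\tau_\alpha(a),\tau_\alpha(a+t),\dots,\tau_\alpha(b-t)\}$ has a connected graph. Let $\pi_\alpha(a,b;I)$ be the representation in whose words $\tau_\alpha(x)$ precedes $\tau_\alpha(x-t)$ exactly for the labels $x\in I$. These are the elliptic representations. In general, a representation as in (b) is the product, in any order, of the elliptic representations attached to the components of its graph.

Let $x\notin I$ be a label, and let $\pi_1,\pi_2$ be the elliptic representations defined by $I$ on $(a,x]$, $(x,b]$. There are non-split sequences
\begin{equation}\label{ses}
\begin{split}
0\to\pi_\alpha(a,b;I)\to\pi_1\times\pi_2\to\pi_\alpha(a,b;I\cup\{x\})\to0,\\
0\to\pi_\alpha(a,b;I\cup\{x\})\to\pi_2\times\pi_1\to\pi_\alpha(a,b;I)\to0.
\end{split}
\end{equation}
For a ribbon $h$ on $[a,b]$ we put $\pi(h)=\pi_0(a,b;\{x:h(x)<0\})$, and we put $\St=\pi_0(a,b;\emptyset)$.

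\begin{fact}\label{ext}
(a) \cite[\S2.1]{Dat} $\Ext^n(\St,\St)$ has dimension one for $n=0,1$ and is zero otherwise. The space $\Ext^1(\pi_0(a,b;\{x\}),\St)$ has dimension one.

(b) \cite[III.3]{SS} An irreducible representation whose words have $g$ letters has projective dimension at most $g-1$ among representations with its central character.
\end{fact}

\subsection{Intertwining operators}

\ali Let $h$ be a ribbon on $[a,b]$. We write $h[a',b']$ for the ribbon on $[a',b']\subset[a,b]$ that agrees with $h$ at interior points. If $a'=b'$, the corresponding factor is omitted from products.

Call $S\subset(a,b]$ \emph{initial} for $h$ if each maximal segment $(x,x']$ of $S$ satisfies $h(x)\le0\le h(x')$, and \emph{final} if each satisfies $h(x)\ge0\ge h(x')$. The final sets are the complements of the initial ones. By \ref{class}, the constituents of the Jacquet modules of $\pi(h)$ for Levi subgroups with two blocks correspond to the initial sets, $S$ being the support of the first factor.

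Call a pair of ribbons $(h_1,h_2)$ \emph{regular} if their common domain contains no $x<x'$ with $h_1(x)\ge0\ge h_2(x)$ and $h_1(x')\le0\le h_2(x')$.

For $\pi_1,\pi_2$ of finite length, let $\pi_1^z$ be the twist of $\pi_1$ by $(1+z)^{\mathrm{val}\det}$ over $\La[[z]]$. Let $J:\pi_2\times\pi_1^z\to\pi_1^z\times\pi_2$ be the standard intertwining operator, defined over $\La((z))$, and let $J'$ be the one in the opposite direction. Write $o(\pi_1,\pi_2)\ge0$ for the order of the pole of $J$. That of $J'$ is $o(\pi_2,\pi_1)$. We abbreviate $o(\pi(h_1),\pi(h_2))$ to $o(h_1,h_2)$.

\begin{fact}[{\cite[IV.1, IV.3]{Wa}, \cite{Sh}}]\label{J}
Under Frobenius reciprocity, $J$ is the unique retraction of $\rr(\pi_2\times\pi_1^z)$ onto its open-orbit term $\pi_1^z\otimes\pi_2$. It is functorial and multiplicative in each variable. Hence $o$ does not increase on subquotients and is subadditive on products. For irreducible $\pi_1,\pi_2$, the composites $JJ'$ and $J'J$ are the same scalar, which is multiplicative in the cuspidal supports. For $(\tau_0(i),\tau_0(j))$ its valuation is $-2$, $1$ or $0$ according as $|i-j|$ is $0$, $1$ or larger.
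\end{fact}

\begin{lemma}\label{poles}
\textup{(a)} If $(h_1,h_2)$ is regular, then $o(h_1,h_2)=0$, and the part of $\rr(\pi(h_1)\times\pi(h_2))$ with the cuspidal support of $\pi(h_1)\otimes\pi(h_2)$ has length one.

\textup{(b)} $o(h,h)\le1$.

\textup{(c)} If the four endpoints of $h_1,h_2$ are distinct, then $JJ'$ is a unit.
\end{lemma}

\begin{proof}
Consider the direct summand of $\rr(\pi(h_2)\times\pi(h_1)^z)$ whose reduction modulo $z$ has the cuspidal support of $\pi(h_1)\otimes\pi(h_2)$. By the geometric lemma it is filtered by terms indexed by the sets that are final for $h_1$ and initial for $h_2$. The empty set gives the open-orbit term. In case (a) there is no other set.

In case (b) there is exactly one other, which gives $\pi(h)\otimes\pi(h)^z$. The central element $\gamma=(\varpi,1)$ acts on the two terms by scalars $\gamma_1,\gamma_2$ whose difference has valuation one. The retraction is $(\gamma-\gamma_2)/(\gamma_1-\gamma_2)$.

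For (c), the valuation of $JJ'$ is minus the scalar product of the roots $\varepsilon_{a_1}-\varepsilon_{b_1}$ and $\varepsilon_{a_2}-\varepsilon_{b_2}$, which are orthogonal.
\end{proof}

\begin{fact}\label{kkko}
The $\pi(h)$ are ladder representations, so $\pi(h)\times\pi(h)$ is irreducible \cite{LM1}. Consequently $\pi(h_1)\times\pi(h_2)$ has an irreducible socle, which is the image of every nonzero morphism $\pi(h_2)\times\pi(h_1)\to\pi(h_1)\times\pi(h_2)$ (\cite{KKKO}, \cite[\S2]{LM2}).
\end{fact}

\subsection{Proof of Theorem B}

Put $\pi_i=\pi(h_i)$ and $P=\pi(h_{12})\otimes\pi(h_{21})$. The ribbons $h_1,h_2$ have no common zero, so $h_1(x)\ge0\ge h_2(x)$ is equivalent to $h_1(x)>h_2(x)$. They differ at both ends of the common domain. Let $x_0<0$ be the last point where $h_1>h_2$, and let $x_1\ge0$ be the first where $h_1<h_2$. Strictly between these points $h_1=h_2$.

\ali\emph{$X$ is irreducible.} Since $h_{12}\ge h_{21}$ on the common domain, this pair is regular in both orders. By \ref{poles}, $J$ reduces to an isomorphism $\pi(h_{21})\times\pi(h_{12})\cong X$. By \eqref{adj}, $P$ then occurs in the Jacquet module of every nonzero subrepresentation and of every nonzero quotient of $X$. It occurs only once in $\rr X$, so $X$ is irreducible.

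\ali\emph{$X$ is a proper subrepresentation of $\pi_1\times\pi_2$.} The part of $\rr(\pi_1\times\pi_2)$ with the cuspidal support of $P$ is filtered by terms indexed by the partitions $(a_1,b_2]=S_1\sqcup S_2$ with $S_i$ initial for $h_i$. If $x\in S_1$ and $x+1\in S_2$, then $h_1(x)>h_2(x)$, so $x<0$. If $x\in S_2$ and $x+1\in S_1$, then $x\ge0$. Moreover $b_2\notin S_1$, since otherwise $h_1(b_2)>h_2(b_2)$. Hence $S_1=(a_1,x]$ with $h_1(x)>h_2(x)$, and the corresponding term is
\[
Q_x=\bigl(\pi(h_1[a_1,x])\times\pi(h_2[x,b_2])\bigr)\otimes\bigl(\pi(h_1[x,b_1])\times\pi(h_2[a_2,x])\bigr).
\]
By \eqref{ses}, the socle of $Q_{x_0}$ is $P$. If $x<x_0$, both factors of a constituent of $Q_x$ differ from those of $P$, by their sign at $x_0$. So $\Ext^1(P,Q_x)=0$ by the K\"unneth formula. Thus $P$ embeds in $\rr(\pi_1\times\pi_2)$, and the second adjunction gives $X\hookrightarrow\pi_1\times\pi_2$. As $x_0>\min(a_1,a_2)$, the term $Q_{x_0}$ is reducible, so the inclusion is proper by \ref{poles}(a).

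\ali\emph{We have $o(h_2,h_1)=0$ and $o(h_1,h_2)\le1$.} The pair $(h_2,h_1)$ is regular by hypothesis. Cut $h_1$ at $x_0$ and $x_1$. Then $\pi_1$ is a subquotient of the product of the three pieces.

The pair $(h_1[a_1,x_0],h_2)$ is regular. Indeed, the point $x'$ of the definition could only be $x_0$, with $h_2(x_0)\ge0$. This forces $x_0=a_2$ and leaves no room for $x$. Symmetrically $(h_1[x_1,b_1],h_2)$ is regular. Hence $o(h_1,h_2)\le o(h_0,h_2)$, where $h_0=h_1[x_0,x_1]=h_2[x_0,x_1]$. Now cut $h_2$ at the same points. Its outer pieces have supports disjoint from that of $h_0$, so $o(h_0,h_2)\le o(h_0,h_0)\le1$.

\ali\emph{Conclusion.} The operators $J'$ and $zJ$ are defined over $\La[[z]]$, and by \ref{poles}(c) both composites are $z$ times a unit. So their reductions $u:\pi_1\times\pi_2\to\pi_2\times\pi_1$ and $v:\pi_2\times\pi_1\to\pi_1\times\pi_2$ satisfy $\ker u=\mathrm{im}\,v$ and $\ker v=\mathrm{im}\,u$. If $v=0$, then $u$ is bijective and $\pi_1\times\pi_2$ is irreducible by \ref{kkko}, which we have excluded. So $\mathrm{im}\,v$ is the socle $X$, and we take $Y=\mathrm{im}\,u$. \qed

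\subsection{Closed walks and Young diagrams}

Call $\phi$ a \emph{common parameter} if it is the parameter of an irreducible representation of $G$ and of one of $G'$. Once $\sigma$ is fixed and $d=ef$, we put $\alpha=r/e$ and $\beta=(r+1)/e$, with denominators $t$ and $t'$.

\begin{lemma}\label{walk}
Let $\sigma$ be a constituent of a common parameter $\phi$. Then all constituents of $\phi$ are among the $\sigma_j$. Draw an arrow $a\to a+t$ for each $\tau_\alpha(a)$ in the cuspidal support for $G$, and an arrow $a+t'\to a$ for each $\tau_\beta(a)$ in the cuspidal support for $G'$. These arrows form a single cycle, which visits no integer twice.
\end{lemma}

\begin{proof}
Let $n$ be the total dimension of the constituents of the form $\sigma_j$. By \ref{class}(a), $nr/d$ and $n(r+1)/d$ are integers, so $n=d$. Both cuspidal supports are determined by $\phi$, as one sees by removing segments from the left. Each interval $[j-1,j]$ is covered by as many ascending as descending arrows, so the arrows form a union of simple cycles. The total ascent $m$ of one cycle satisfies $m\alpha,m\beta\in\Z$, so $e$ divides $m$. The total ascent of all the cycles is $e$.
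\end{proof}

In particular \ref{class}(b) applies to both cuspidal supports. Write $\pi_\alpha(a,b)$ for $\pi_\alpha(a,b;I)$ when $I$ is the set of negative labels.

\begin{prop}\label{young}
If an irreducible representation of $G$ has a common parameter $\phi$ and starts with $\sigma$, then $\phi=\phi(\sigma,\lambda)$ for a unique $\lambda\in\mathcal P(e,r)$.

Conversely let $\lambda=(u_j\,|\,v_j)_{1\le j\le k}\in\mathcal P(e,r)$. Then $\pi(\sigma,\lambda)$ and $\pi'(\sigma,\lambda)$ exist and are unique. There are $k$-periodic sequences $(a_i)_{i\in\Z}$ and $(b_i)_{i\in\Z}$, enumerating the $-u_j-1$ and the $v_j$, such that
\[
\pi(\sigma,\lambda)=\mathop{\times}_{i=0}^{k-1}\pi_\alpha(a_i,b_i),\qquad
\pi'(\sigma,\lambda)=\mathop{\times}_{i=0}^{k-1}\pi_\beta(a_i,b_{i+1}).
\]
\end{prop}

\begin{proof}
Number the turning points of the cycle so that it ascends from $a_i$ to $b_i$ and then descends to $a_{i-1}$. The components of the two graphs correspond to the segments $(a_i,b_i]$ and $(a_i,b_{i+1}]$. A representation starts with $\sigma=\sigma_0$ exactly when every source of its orientation involves $\sigma_0$. Each component has at least one source, and at most one vertex involving $\sigma_0$. So, for either group, such a representation exists exactly when $a_i<0\le b_i$ for all $i$, and it is then the displayed product.

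In that case the $-a_i-1$ and the $b_i$ are the Frobenius coordinates of a diagram $\lambda$, and $\phi=\phi(\sigma,\lambda)$. Finally, by the abacus, $\lambda$ has empty $t$-core exactly when the $-u_j-1$ can be matched with the $v_j$ in pairs congruent modulo $t$. This says that $\phi(\sigma,\lambda)$ is a parameter for $G$. The same holds for $t'$ and $G'$.
\end{proof}

\section{The cohomology of the towers}

\subsection{Reminders on the stack of bundles}

\ali We use the sheaf theory of \cite{HHS}, obtained from \cite{Sc} by \'etale realization. It is a six-functor formalism with excision, and on $\Bun_n$ it gives the category $D(\Bun_n)$ of \cite{FS}. The semistable locus in degree $m$ is the open substack $[*/G_{n,m}]$. We regard representations of $G_{n,m}$ as sheaves by extension by zero, and write $A^\sst$ for the restriction of $A$ to the semistable locus.

Let $T$ be the Hecke operator of the standard representation, normalized to raise degrees. The stalk of $TA$ at $\G$ is $R\Gamma(\mathbb P^{n-1},A)[n-1](\frac{n-1}2)$, where $\mathbb P^{n-1}$ parametrizes the subsheaves of $\G$ of colength one at $\infty$.

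\begin{fact}\label{FS}
(a) \cite[IX.2, IX.5, X.1]{FS} Hecke operators preserve compact objects and ULA objects. They extend to an action of the perfect complexes on the stack $\mathcal X$ of $n$-dimensional representations of $W_K$, in which the universal representation $\V$ acts by $T$. The ring $\mathfrak Z=\OO(\mathcal X)$ acts by excursion operators, commuting with Hecke operators.

(b) \cite[Theorem 1.0.3]{HKW} On an irreducible representation of $G_{n,m}$, the ring $\mathfrak Z$ acts by evaluation at its parameter.

(c) \cite[IX.3]{FS} For $U\subset G$ open and pro-$p$,
\[
(T\,\mathrm{ind}_U^G\La)^\sst=R\Gamma_c(\M_U,\La)[d-1](\tfrac{d-1}2).
\]
This is a compact complex of representations of $G'$, with a continuous action of $W_K$. The same holds over $\Z_\ell[\sqrt q]$.
\end{fact}

For a semisimple $\phi$, let $\CC_\phi$ be the homotopy category of compact ULA objects killed by a power of the maximal ideal of $\phi$ in $\mathfrak Z$. Its objects have finite support, and their stalks are bounded with cohomology of finite length.

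\ali Consider the stack of extensions $0\to\G_1\to\G\to\G_2\to0$, where $\G_i$ has rank $n_i$ and degree $m_i$. Let $\mathfrak p,\mathfrak q$ be the maps to $\G$ and to $(\G_1,\G_2)$. The normalized Eisenstein functor is the associative product
\[
A\star B=\mathfrak p_!\mathfrak q^*\bigl(A|\det|^{n_2/2}\boxtimes B|\det|^{-n_1/2}\bigr)[n_1m_2-n_2m_1].
\]
It preserves the objects that are both compact and ULA \cite[Theorem 1.2.1]{HHS}. The Harder--Narasimhan filtration gives three properties.
\begin{description}
\item[(E1)] If $m_1/n_1>m_2/n_2$, then $(A\star B)^\sst=0$.
\item[(E2)] If the slopes are equal, $(A\star B)^\sst=A^\sst\times B^\sst$. For representations, $A\star B=A\times B$.
\item[(E3)] The extension by zero of an irreducible representation on any stratum is, up to shift, a product $\pi_1\star\dots\star\pi_s$ of irreducible representations whose slopes are the decreasing slopes of that stratum.
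\end{description}

The next lemma is the argument of Braverman and Gaitsgory \cite{BG}; compare \cite[IX.7]{FS}.

\begin{lemma}\label{filt}
Let $V$ be an algebraic representation of $(\GL_n)^s$, where $n=n_1+n_2$. Then $T_V(A\star B)$ has a finite $W_K^s$-equivariant filtration. Its associated graded object is the Eisenstein functor applied to $T_{V'}(A\boxtimes B)$, where $V'$ is the restriction of $V$ to $(\GL_{n_1}\times\GL_{n_2})^s$. This is functorial in $V$ and compatible with fusion and permutation of the legs. In particular $\CC_\phi\star\CC_{\phi'}\subset\CC_{\phi\oplus\phi'}$.
\end{lemma}

\begin{proof}
By base change, $T_V(A\star B)$ is a $!$-pushforward from the stack classifying a bundle, a subbundle, and a modification of the bundle at $s$ points. Stratify this stack by the degree of the saturation of the subbundle in the modified bundle. Excision gives the filtration.

Each stratum classifies modifications of extensions. Push forward first along the map that remembers only the modified extension and the two modifications of $\G_1,\G_2$. The fibres of this map are semi-infinite orbits, so it replaces the Satake sheaf of $V$ by its constant term. That is the Satake sheaf of $V'$, functorially and compatibly with the symmetric fusion product \cite[VI.7.13, VI.9.6, VI.11]{FS}, up to a shift and a Tate twist. If the degrees of $\G_1,\G_2$ increase by $\mu_1,\mu_2$, these are $[c](c/2)$ with $c=n_1\mu_2-n_2\mu_1$. They are absorbed by the shift and the characters in the definition of $\star$.

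For $V$ trivial the filtration has one step. So excursion operators on $A\star B$ may be computed on the graded object, which gives the last assertion.
\end{proof}

We shall need the known case $r=-1$ in the following form.

\begin{fact}[{\cite[2.3.5]{B1}, \cite{FGL}, \cite[Th\'eor\`eme A]{Dat}}]\label{boyer}
Let $\rho=\tau_{-1/e}(0)$. The sheaf $T\rho$ is supported on the trivial bundle. Its cohomology is $\pi_0(0,e;\{1,\dots,i\})\otimes\sigma_{i+1}$ in degree $i$ for $0\le i<e$, and zero in other degrees. Its monodromy endomorphism $N$ satisfies $N^{e-1}\ne0$ in the derived category.
\end{fact}

\subsection{Cohomology with integral coefficients}

The first proposition rests on a description of $\M$ by a determinant, as in Weinstein's for $r=0$ \cite{We}. For the related Stein property see \cite{Ha,Ya}.

\begin{prop}\label{vanish}
The complexes $R\Gamma_c(\M_U,\mathbb F_\ell)$ and $R\Gamma_c(\M_U,\Z_\ell)$ have no cohomology below degree $d-1$. Hence $H^{d-1}_c(\M_U,\Z_\ell)$ is torsion free. The same holds for $\M_U/\varpi^\Z$.
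\end{prop}

\begin{proof}
We have $\E^\vee\otimes\E'\cong\OO(1/d)^d$. So the space of all maps $\E\to\E'$ is the perfection of the open unit polydisc of dimension $d$ over $\mathbb C_p^\flat$ \cite[II.2.5]{FS}. The determinant maps it to the space of sections of $\OO(1)$, a perfected disc. The space $\M$ is the preimage of the $K^\times$-torsor $\Sigma$ of sections with divisor $\infty$.

Let $B$ be a concentric open polydisc of smaller radius, and let $Z\subset B$ be the fibre over a point of $\Sigma$. It is the zero locus of one function. Thus $B\setminus Z$ is an increasing union of rational subsets, each the perfection of a smooth affinoid of dimension $d$. The cohomology of such an affinoid with coefficients in $\Z/\ell^m$ is finite, and zero above degree $d$ \cite{Be}. By Poincar\'e duality, $H^n_c(B\setminus Z)=0$ for $n<d$. Also $H^n_c(B)=0$ for $n<2d$. By excision, $H^n_c(Z)=0$ for $n<d-1$.

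By base change the same holds for the preimage in $B$ of a compact open subset of $\Sigma$. We may shrink $U$ so that it preserves every $B$, because taking invariants under a pro-$p$ group is exact. The quotients of the $U$-stable preimages exhaust $\M_U$, and each lies in a quasi-compact open subset. The bound survives the limit over $m$ and the colimit over these subsets. Finally, $\M_U/\varpi^\Z$ is isomorphic to an open and closed subspace of $\M_U$.
\end{proof}

\begin{prop}\label{adm}
For open pro-$p$ subgroups $U\subset G$ and $U'\subset G'$, the $\Z_\ell$-module $H^n_c(\M_U/\varpi^\Z,\Z_\ell)^{U'}$ is finitely generated.
\end{prop}

\begin{proof}
We work over $R=\Z_\ell[\sqrt q]$. The Hecke algebras of $(G/\varpi^\Z,U)$ and $(G'/\varpi^\Z,U')$ are finite modules over a finitely generated excursion algebra \cite[\S3]{DHKM}, whose geometric points are semisimple representations of $W_K$. Let $Z,Z'$ be their supports. By \ref{FS}(c), our module is finite over the excursion algebra. It is supported on $Z\cap Z'$, since excursion operators commute with $T$. It suffices to see that $Z\cap Z'$ is finite over $R$.

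A point in characteristic zero is a common parameter, with bounded ramification and with determinant trivial on $\varpi$. By \ref{walk} it is a sum of $\sigma_j$ with $|j|\le d$. There are finitely many such parameters, and the condition on the determinant makes them integral.

A point in characteristic $\ell$ lifts to $Z$ and to $Z'$, as the Hecke algebras are flat over $R$. The constituents of the reduction of an irreducible representation of $W_K$ are Tate twists of one another \cite{Vi}. So the first step in the proof of \ref{walk} applies, and all constituents of the point are Tate twists of one another. The Tate twist has finite order, so again there are finitely many points.

Thus $Z\cap Z'$ is quasi-finite over the complete ring $R$, and all points of its generic fibre are integral. It is therefore finite.
\end{proof}

\subsection{Twisting functors}

\ali Let $\widehat{\mathcal X}$ be the base change of $\mathcal X$ to the completion of $\mathfrak Z$ at $\phi$. This completion acts on $\CC_\phi$, and $\CC_\phi$ is idempotent complete. So the direct summands of vector bundles pulled back from $\mathcal X$ to $\widehat{\mathcal X}$ act on $\CC_\phi$ by exact functors, compatibly with tensor products.

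Put $\V$ in Weil--Deligne form, and let $I_K$ be the inertia group. By Hensel's lemma, $\Hom_{I_K}(\sigma,\V)$ has a largest direct summand $\V_\sigma$ on which Frobenius is topologically unipotent. The map $\bigoplus_\sigma\sigma\otimes\V_\sigma\to\V$ is an isomorphism, since it is one at the closed point of $\widehat{\mathcal X}$. The rank of $\V_\sigma$ is the multiplicity of $\sigma$ in $\phi$. Let $T_\sigma$ be the action of $\V_\sigma$.

For fixed $\sigma$ write $T_j=T_{\sigma_j}$. The monodromy is given by morphisms of bundles $n_j:\V_{\sigma_{j+1}}\to\V_{\sigma_j}$. Let $\LL_j$ be the autoequivalence of $\CC_\phi$ defined by $\det\V_{\sigma_j}$. For $\theta:\Z\to\Z$ put
\[
\LL_\theta=\prod_j\LL_j^{\theta(j)-\theta(j-1)}.
\]
If $\phi=\phi_S$, then $\LL_j=T_j$ for $j\in S$, and $\LL_\theta$ raises degrees by $\theta[S]:=\sum_{j\in S}(\theta(j)-\theta(j-1))$.

\begin{lemma}\label{twist}
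For $A\in\CC_{\phi_S}$ and $B\in\CC_{\phi_{S'}}$ we have $\LL_\theta(A\star B)\cong\LL_\theta A\star\LL_\theta B$.
\end{lemma}

\begin{proof}
It suffices to treat $\LL_j$, the case of its inverse following formally. By \ref{filt}, $T_j(A\star B)$ is filtered by $T_jA\star B$ and $A\star T_jB$. This settles the case $j\notin S\cap S'$.

If $j\in S\cap S'$, then $\LL_j(A\star B)$ is the sign component of $T_j^2(A\star B)$ under the exchange of the two legs. The graded pieces are $T_j^2A\star B$, $A\star T_j^2B$ and $(T_jA\star T_jB)^{\oplus2}$. The exchange is trivial on the first two, where it is the symmetry of the square of a line bundle. It swaps the two summands of the third.
\end{proof}

\subsection{Sheaves attached to arcs}

\ali An \emph{arc} on $[a,b]$ is a function $h:[a,b]\cap\Z\to\frac12\Z$ that takes integer values exactly at $a$ and $b$. Put
\[
\F(h)=\LL_{\lfloor h\rfloor}\St\in\CC_{\phi_{(a,b]}}.
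\]
This sheaf lives on bundles of degree $h(b)-h(a)$, and $\LL_\theta\F(h)=\F(h+\theta)$. By \ref{ext}(a), its self-extensions have dimension one in degrees $0$ and $1$, and vanish otherwise.

Given an interior point $x$, let $h^-$ be obtained from $h$ by lowering $h(x)$ by one. Let $h',h''$ be the arcs on $[a,x]$, $[x,b]$ that take the value $h(x)-\frac12$ at $x$ and agree with $h$ elsewhere.

\begin{lemma}\label{rib}
If $h$ is a ribbon with $m$ negative values, then $\F(h)\cong\pi(h)[-m]$.
\end{lemma}

\begin{proof}
Fix $x$ and put $\Phi=\LL_{x+1}\LL_x^{-1}[1]$. We must show that $\Phi\pi(h)\cong\pi(h^-)$ when $h(x)>0$. For $b-a=2$ this follows from \ref{boyer}.

In general let $\mathcal A$ be the Serre category generated by the $\pi(h)$ with $h(x)>0$. Let $\Pi$ be a product, in any order, of $\pi_0(x-1,x+1;\emptyset)$ and the remaining supercuspidals. By \ref{twist}, $\Phi\Pi$ is the same product with $\pi_0(x-1,x+1;\{x\})$ in place of that factor. Each $\pi(h)\in\mathcal A$ has a word in which the letters with parameters $\sigma_x,\sigma_{x+1}$ are adjacent. So $\pi(h)$ is the socle of one such product $\Pi$, and the cosocle of the reversed product $\Pi'$. Likewise $\pi(h^-)$ is the socle of $\Phi\Pi$ and the cosocle of $\Phi\Pi'$.

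Fix a bundle $\G$ at which some $\Phi\pi(h)$ is nonzero. Choose $h$ and $n$ so that $H^n(\Phi\pi(h))_\G\ne0$ with $n$ maximal. The kernel of $\Pi'\to\pi(h)$ lies in $\mathcal A$, so $H^n(\Phi\Pi')_\G$ surjects onto this group. Hence $\G$ is trivial and $n=0$. Using $\Pi$, the minimal degree is also $0$. So $\Phi$ is an exact faithful functor from $\mathcal A$ to representations. Therefore $\Phi\pi(h)$ is the image of a nonzero map $\Phi\Pi'\to\Phi\Pi$. These two representations are multiplicity free, so the image is $\pi(h^-)$.
\end{proof}

Apply $\LL_{\lfloor h\rfloor}$ to \eqref{ses} with $\alpha=0$ and $I=\emptyset$. For every arc $h$ and interior point $x$ we obtain distinguished triangles
\begin{align}
\F(h^-)\to\F(h)\to\F(h')\star\F(h''),\label{t1}\\
\F(h^-)[1]\to\F(h'')\star\F(h')\to\F(h).\label{t2}
\end{align}

Let $\bar h$ be the affine function that agrees with $h$ at $a$ and $b$. Call $h$ \emph{straight} if $|h-\bar h|\le\frac12$. Put
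\begin{gather*}
I(h)=\{x:\bar h(x)\in\Z,\ h(x)<\bar h(x)\},\\
\delta(h)=|I(h)|+2\,\#\{(x,m)\in\Z^2:h(x)<m<\bar h(x)\}.
\end{gather*}

\begin{prop}\label{arc}
If $\bar h$ has slope $\alpha$, then $\F(h)^\sst\cong\pi_\alpha(a,b;I(h))[-\delta(h)]$. If $h$ is straight, $\F(h)$ is supported on the semistable locus.
\end{prop}

\begin{proof}
We may assume $[a,b]=[0,e]$ and $\bar h(x)=\alpha x$, with $\alpha=r/e$. In this proof $e$ and $r$ are arbitrary. By \ref{twist}, \ref{rib} and (E1), we have the following vanishing.

$(*)$ \emph{Let $A\in\CC_{\phi_S}$ and $B\in\CC_{\phi_{(0,e]\setminus S}}$. If $h-\theta$ is a ribbon and $A$ lives in degree $>\theta[S]$, then $\Ext^*(\F(h),A\star B)=0$.}

\emph{Support.} Let $h$ be straight. Suppose that the support contains an unstable bundle, and choose one with maximal polygon. It is closed in the open substack of bundles whose polygon is not strictly larger, and $\F(h)$ is extended by zero from that substack. So $\F(h)$ has a nonzero map to a shift of the extension by zero of an irreducible representation on this stratum. By (E3) the target is a shift of some $A\star B$ as in $(*)$, with $A$ in degree $>\alpha|S|$. For $0\le c<1$ put $\theta_c(x)=\lfloor\alpha x+c\rfloor$. Each $h-\theta_c$ is a ribbon, and the mean of $\theta_c[S]$ over $c$ is $\alpha|S|$. This contradicts $(*)$.

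\emph{Constituents.} Let $h$ still be straight, and let $x$ be a label. If $x\in I(h)$, apply $(*)$ with $\theta=\theta_0-1_{\{x\}}$ and $S=(0,x]$. Otherwise apply it with $\theta=\theta_0+1_{\{x\}}$ and $S=(x,e]$. In both cases take for $A,B$ representations of groups with the same slope as $G_{ef,r}$. By \eqref{adj}, no word of a constituent of $\F(h)$ begins with the letters making up $S$. So all constituents are isomorphic to $\pi_\alpha(0,e;I(h))$.

Mapping an irreducible quotient of the top cohomology into the bottom cohomology gives a nonzero self-extension of degree $\le0$. It must be a scalar, so $\F(h)$ is a shift of this irreducible representation. Comparing \eqref{t1} with \eqref{ses}, the shift is $[m_r-|I(h)]|$-free of any other dependence on $h$; precisely,
\[
\F(h)\cong\pi_\alpha(0,e;I(h))\bigl[m_r-|I(h)|\bigr]
\]
with $m_r$ independent of the straight arc $h$ of slope $\alpha$.

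\emph{General arcs.} If $h(x)-\frac12>\bar h(x)$, then \eqref{t1} and (E1) give $\F(h^-)^\sst\cong\F(h)^\sst$. If $h(x)-\frac12<\bar h(x)$, then \eqref{t2} gives $\F(h^-)^\sst\cong\F(h)^\sst[-2]$. These moves connect every arc to a straight one. This proves the formula up to the shift $[m_r]$.

\emph{The shift.} We have $m_0=0$. Also $m_{r+ef}=m_r$, because $\prod_j\LL_j^f$ is the action of $\det\V$, which tensors bundles with $\OO(1)$. So it suffices to prove $m_r\ge m_{r+1}$.

Take $h(x)=\lceil\alpha x\rceil-\frac12$ at interior points, and put $\pi=\pi_\alpha(0,e;I(h))$. Its words have $g=|I(h)|+1$ letters. We have $T_1\F(h)=\F(h^+)$, where $h^+=h+1$ on $[1,e]$, and $\delta(h^+)=0$. So $(T\pi)^\sst$ has nonzero cohomology in degree $m_r-m_{r+1}-(g-1)$. After an unramified twist, $\varpi$ acts trivially on $\pi$. By \ref{FS}(c) and \ref{vanish}, $(TP)^\sst$ lies in degrees $\ge0$ for every projective representation $P$ of $G_{ef,r}/\varpi^\Z$. By \ref{ext}(b), $(T\pi)^\sst$ then lies in degrees $\ge-(g-1)$.
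\end{proof}

\begin{lemma}\label{N}
The first map of \eqref{t1} may be taken to be the map induced by $n_x$.
\end{lemma}

\begin{proof}
By \ref{ext}(a) and \ref{rib}, the space of maps $\F(h^-)\to\F(h)$ is a line. So we need only show that $n_x$ is nonzero. It commutes with the $\LL_\theta$, so one arc on $[a,b]=[0,e]$ suffices. By \ref{arc}, the representation $\rho$ of \ref{boyer} is attached to an arc. On $T\rho$ the nonzero map $N^{e-1}$ is given by $n_1\cdots n_{e-1}$.
\end{proof}

\subsection{Cohomology with $\ell$-adic coefficients}

\ali Put $\bar G=G/\varpi^\Z$. By \ref{adm}, $\mathbf H^n$ is the direct sum of its generalized eigenspaces $\mathbf H^n_\phi$ under $\mathfrak Z$. The constituents of $\mathbf H^n_\phi$ under $G\times G'$ have the form $\pi_1^\vee\otimes\pi_1'$, where $\pi_1,\pi_1'$ have parameter $\phi$. So $\phi$ is a common parameter and $\mathbf H^n_\phi$ has finite length. Decompose it as in 3.3, $\mathbf H^n_\phi=\bigoplus_\sigma\sigma\otimes\mathbf H^n_{\phi,\sigma}$.

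Let $V$ be a representation of $\bar G$ lying in $\CC_\phi$, and put $F_\sigma V=(T_\sigma V)^\sst$. A projective resolution of $V$ and \ref{FS}(c) give a spectral sequence
\begin{equation}\label{sseq}
\Tor_m^{\bar G}(\mathbf H^n_{\phi,\sigma},V)\Longrightarrow H^{n-m}(F_\sigma V).
\end{equation}
Recall that $\Tor_m(\pi_1^\vee,V)$ is dual to $\Ext^m(V,\pi_1)$.

Suppose that $V=V_1\times\dots\times V_s$. Then \ref{filt} filters $T_\sigma V$ by products in which $T_\sigma$ is applied to one factor. Unless that factor is the last, such a product is supported on bundles with a quotient of slope $r/d$, and these are unstable. Hence
\begin{equation}\label{last}
F_\sigma V=(V_1\star\dots\star V_{s-1}\star T_\sigma V_s)^\sst,
\end{equation}
compatibly with Frobenius and monodromy. The same holds with coefficients in a finite $\La$-algebra.

\begin{lemma}\label{start}
If $\mathbf H^n_{\phi,\sigma}\ne0$, then $\phi=\phi(\sigma,\lambda)$ with $\lambda\in\mathcal P(e,r)$, and all $G$-constituents of $\mathbf H^n_{\phi,\sigma}$ are isomorphic to $\pi(\sigma,\lambda)^\vee$.
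\end{lemma}

\begin{proof}
Let $\pi^\vee$ be a constituent, let $(\rho_1,\dots,\rho_g)$ be a word of $\pi$, and put $V=\rho_g\times\dots\times\rho_1$. By \eqref{adj} and \ref{class}(b), $\Tor_0(\pi^\vee,V)\ne0$, while $\Tor_*(\pi_1^\vee,V)=0$ for every other irreducible $\pi_1$. Take the largest degree $n$ in which $\pi^\vee$ occurs. Then \eqref{sseq} gives $H^n(F_\sigma V)\ne0$. By \eqref{last}, $T_\sigma\rho_1\ne0$, so $\sigma$ occurs in the parameter of $\rho_1$. Thus $\pi$ starts with $\sigma$, and \ref{young} applies.
\end{proof}

\ali Fix $(\sigma,\lambda)$. Write $\phi,\pi,\pi'$ for the attached objects, and take $a_i,b_i$ as in \ref{young}. Define an increasing sequence of rational numbers by
\[
y_0=-\alpha a_0,\qquad y_{i+1}=y_i+(b_{i+1}-a_i)/e.
\]
Then $y_{i+k}=y_i+1$. The numbers $\alpha(b_i-a_i)$ and $\beta(b_{i+1}-a_i)$ are integers, and hence so are all $y_i+\alpha a_i$ and $y_i+\alpha b_i$. Let $h_{i,j}$ be the arc on $[a_i,b_j]$ with end values $y_i+\alpha a_i$ and $y_j+\alpha b_j$, and with interior values
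\[
h_{i,j}(x)=\lceil y_i+\alpha x\rceil-\tfrac12\quad(x<0),\qquad
h_{i,j}(x)=\lfloor y_j+\alpha x\rfloor+\tfrac12\quad(x\ge0).
\]
Put $\F_{i,j}=\F(h_{i,j})$. The arc $h_{i,i}$ is straight of slope $\alpha$, the arc $h_{i,i+1}$ has slope $\beta$, and $T_\sigma\F_{0,0}=\F_{0,k}$.

\begin{prop}\label{key}
The cohomology of $F_\sigma\pi$ lies in degrees $i(\lambda)-k+1,\dots,i(\lambda)$. In the first and in the last of these degrees it is isomorphic to $\pi'$.
\end{prop}

\begin{proof}
For $0\le i\le k-1$ put
\[
E_i=\bigl(\F_{k-1,k-1}\star\dots\star\F_{i+1,i+1}\star\F_{i,k}\star\F_{i-1,i}\star\dots\star\F_{0,1}\bigr)^\sst.
\]
By \ref{arc}, $\pi_\alpha(a_i,b_i)=\F_{i,i}[m_i]$ with $m_i=|I(h_{i,i})|$. So \eqref{last} gives $F_\sigma\pi=E_0[\sum m_i]$.

\emph{The complex $E_{k-1}$.} All its factors have slope $\beta$. At interior points, $\bar h_{i,i+1}(x)$ lies strictly between $y_i+\alpha x$ and $y_{i+1}+\alpha x$. So $I(h_{i,i+1})$ is the set of negative labels, and points $x\ge0$ contribute nothing to $\delta(h_{i,i+1})$. A point $x<0$ contributes $w(x-a_i)$ to $\delta(h_{i,i+1})-m_i$. Summing over $x$ and $i$ gives $i(\lambda)-k+1$. By (E2) and \ref{arc},
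\[
E_{k-1}[\textstyle\sum m_i]\cong\pi'[-(i(\lambda)-k+1)].
\]

\emph{Resolving the crossings.} Let $1\le i\le k-1$. Put $\theta(x)=\lceil y_0+\alpha x\rceil$ for $x<0$, and $\theta(x)=\lfloor y_0+\alpha x\rfloor+1$ for $x\ge0$. We have $y_0\le y_{i-1}<y_i<y_k=y_0+1$. Hence $h_1=h_{i,i}-\theta$ and $h_2=h_{i-1,k}-\theta$ are ribbons, and they satisfy the inequalities of Theorem B. Their endpoints are distinct by \ref{walk}. Moreover $h_{12}=h_{i,k}-\theta$ and $h_{21}=h_{i-1,i}-\theta$, and the two pairs of ribbons have the same total number of negative values.

Apply $\LL_\theta$ to the sequences of Theorem B. By \ref{twist} and \ref{rib} we get triangles
\begin{gather*}
\F_{i,k}\star\F_{i-1,i}\to\F_{i,i}\star\F_{i-1,k}\to\mathcal Y,\\
\mathcal Y\to\F_{i-1,k}\star\F_{i,i}\to\F_{i,k}\star\F_{i-1,i}.
\end{gather*}
Multiply by the remaining factors of $E_i$ and restrict to the semistable locus. The middle term of the second triangle vanishes by (E1). Indeed, it ends with $\F_{i,i}\star\F_{i-2,i-1}\star\dots\star\F_{0,1}$, which consists of one arc of slope $\alpha<\beta$ and of arcs of slope $\beta$. We obtain a triangle
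\[
E_i\to E_{i-1}\to E_i[-1].
\]
So passing from $E_i$ to $E_{i-1}$ preserves the lowest cohomology group and moves the highest one up by one degree.
\end{proof}

\begin{prop}\label{main}
Suppose that $\varpi$ acts trivially on $\pi$. Then $\mathbf H^n_{\phi,\sigma}$ is isomorphic to $\pi^\vee\otimes\pi'$ for $n=i(\lambda)$, and is zero otherwise.
\end{prop}

\begin{proof}
Put $\pi_i=\pi_\alpha(a_i,b_i)$. By \ref{arc}, $\Ext^*(\pi_i,\pi_i)$ has dimension one in degrees $0$ and $1$ and vanishes otherwise. The class in degree one comes from unramified twists. The product $\bigotimes\pi_i$ is the whole part of $\rr\pi$ with its cuspidal support. By \eqref{adj} and the K\"unneth formula, $\Ext^*_{\bar G}(\pi,\pi)$ is therefore the exterior algebra on the space of infinitesimal unramified twists of the $\pi_i$ that are trivial on $\varpi$. This space has dimension $k-1$.

By \ref{start}, all constituents of $\mathbf H^n_{\phi,\sigma}$ are $\pi^\vee$. So if this module is nonzero, its $\Tor_0$ and $\Tor_{k-1}$ against $\pi$ are nonzero, and the higher ones vanish. Let $n_-\le n_+$ be the extreme degrees in which it is nonzero. By \eqref{sseq}, the extreme degrees of $F_\sigma\pi$ are $n_--k+1$ and $n_+$. By \ref{key}, $n_-=n_+=i(\lambda)$. The module $H=\mathbf H^{i(\lambda)}_{\phi,\sigma}$ satisfies $H\otimes_{\bar G}\pi\cong\pi'$.

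It remains to show that $H$ is semisimple over $G$. Let $R$ be the quotient of $\La[z_0,\dots,z_{k-1}]$ by $\sum(b_i-a_i)z_i$ and all $z_iz_j$. Let $\tilde\pi$ be the product over $R$ of the twists $\tilde\pi_i=\pi_i\otimes(1+z_i)^{\mathrm{val}\,\mathrm{Nrd}}$. It is the universal self-extension of $\pi$ over $\bar G$. It does not depend on the order of its factors, whose cuspidal supports are disjoint and joined by no edge.

Frobenius acts trivially on $T_\sigma\pi_i$, since this object has only scalar endomorphisms. By the projection formula and the case of $\GL_1$, it acts on $T_\sigma\tilde\pi_i$ by $1+z_i$. Placing the $i$-th factor last in \eqref{last}, we see that it acts on $F_\sigma\tilde\pi$ by $1+z_i$. This holds for every $i$, and the $z_i-z_j$ generate the maximal ideal of $R$. So that ideal kills the top cohomology $H\otimes_{\bar G}\tilde\pi$.

Dually, every map from $\tilde\pi$ to the contragredient of $H$ factors through $\pi$. This contragredient is therefore semisimple over $G$. Otherwise it would contain a non-split extension of $\pi$ by a sum of copies of $\pi$, and by universality $\tilde\pi$ would map to that extension without factoring through $\pi$.
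\end{proof}

Together with \ref{start}, this proves Theorem A(b). For (c), note that the monodromy maps $\mathbf H^n_{\phi,\sigma_1}$ to $\mathbf H^n_{\phi,\sigma}$. Both can be nonzero only if all $b_i\ge1$. In that case $\phi=\phi(\sigma_1,\lambda^+)$ with $\lambda^+=(u_j+1\,|\,v_j-1)_j$.

\begin{prop}\label{mono}
If $i(\lambda^+)=i(\lambda)=n$, then $n_0:\mathbf H^n_{\phi,\sigma_1}\to\mathbf H^n_{\phi,\sigma}$ is an isomorphism.
\end{prop}

\begin{proof}
We have $i(\lambda^+)-i(\lambda)=\sum_{i=0}^{k-1}w(-a_i)$. So none of the intervals
\[
[y_i,\ y_i-a_i/e]=[y_i,\ y_{i+1}-b_{i+1}/e]
\]
contains an integer. In particular $0$ is not a label, and $\pi(\sigma_1,\lambda^+)=\pi$. An integer lies in one of the gaps between these intervals. After a cyclic renumbering we may thus assume $y_0-\lfloor y_0\rfloor<b_0/e$.

Apply \eqref{t1} to $h=h_{0,k}$ and $x=0$. By \eqref{last} and \ref{N}, the cone of $n_0:F_{\sigma_1}\pi\to F_\sigma\pi$ is a shift of
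\[
\bigl(\F_{k-1,k-1}\star\dots\star\F_{1,1}\star\F(h')\star\F(h'')\bigr)^\sst.
\]
The arc $h''$ on $[0,b_0]$ has degree $\alpha b_0+y_0-\lfloor y_0\rfloor<\beta b_0$, so the cone vanishes by (E1). In top degree, this says that our map becomes an isomorphism after applying $\otimes_{\bar G}\,\pi$. By \ref{main} it is an isomorphism.
\end{proof}

\end{document}
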